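\documentclass[11pt]{amsart}

\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
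\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}

\title{A degree bound for the syzygies of secant varieties of Segre products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove a Noetherian property for representations of a category of arrays with varying numbers of rows and columns. We deduce that, in characteristic 0, the ideal of the $r$-th secant variety of a Segre product is generated in degrees bounded by a function of $r$ alone. The same holds for each syzygy module, and for every $\Delta$-variety of bounded rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Representations of the product category $\FI^m$ encode families of representations of products of $m$ symmetric groups and hence, by Schur--Weyl duality, of products of $m$ general linear groups. For each fixed $m$ they are well understood. Li and Yu \cite{LiYu} proved the Noetherian property and a shift theorem. Zeng \cite{Zeng} refined the shift theorem and classified the finitely generated injective modules in characteristic 0. (See \cite{Ganapathy} for a recent account of structure theorems of this kind.) These results concern one value of $m$ at a time. In geometry, however, $m$ is the order of a tensor, and one wants finiteness statements that are uniform in $m$.

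The basic test case is the secant variety $\sigma_r \subseteq V_1 \otimes \cdots \otimes V_m$ of the Segre product, that is, the closure of the set of sums of $r$ pure tensors. Is its ideal generated in degrees bounded independently of $m$ and of the spaces $V_j$? Does the same hold for higher syzygies? Snowden \cite{Snowden} introduced $\Delta$-varieties and $\Delta$-modules to study such questions. He showed that the syzygies of any one degree come from finitely many ``master syzygies'', which leaves the problem of bounding the degrees.

Draisma and Kuttler \cite{DK} proved that $\sigma_r$ is defined \emph{set-theoretically} in bounded degree. Raicu \cite{Raicu} proved that the ideal of $\sigma_2$ is generated by cubics, and Oeding and Raicu \cite{OR} treated the tangential variety. Sam \cite{Sam1, Sam2} bounded the degrees of equations and syzygies for secant varieties of \emph{Veronese} embeddings; see also \cite{Laudone} for Pl\"ucker embeddings. Sam's proof rests on a well-quasi-order on monomials. For Segre products the monomials are matrices over a finite alphabet, which are not well-quasi-ordered. To our knowledge the question has remained open for general $r$, even for the generators of the ideal. In this paper we answer it.

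\subsection{Main results}
Throughout, $k$ is an algebraically closed field of characteristic 0. Fix a finite dimensional vector space $V$. Consider the $k$-linear category whose objects are pairs $(A,B)$ of finite sets, thought of as the rows and columns of an array. Its morphism space from $(A,B)$ to $(A',B')$ is
\[
\bigoplus_{A \hookrightarrow A', \ B \hookrightarrow B'} V^{\otimes (A' \times B' \setminus A \times B)}.
\]
Thus a morphism inserts rows and columns and fills the new cells with vectors. A \emph{module} is a $k$-linear functor from this category to vector spaces. We say that a module has \emph{rank at most $\rho$} if every insertion of a set of columns that is skew-symmetric in some $\rho+1$ rows acts on it as zero.

\begin{theorem} \label{thm:noetherian}
Every submodule of a finitely generated module of finite rank is finitely generated.
\end{theorem}

Following \cite{Snowden}, a \emph{$\Delta$-variety} $\cX$ assigns to all finite dimensional spaces $V_1, \ldots, V_m$ a closed subvariety $\cX(V_1, \ldots, V_m) \subseteq V_1 \otimes \cdots \otimes V_m$. The assignment must be compatible with linear maps of the factors and with their permutations, and must satisfy $\cX(V_1, V_2, V_3, \ldots) \subseteq \cX(V_1 \otimes V_2, V_3, \ldots)$. We say that $\cX$ has \emph{bounded rank} if there is a $\rho$ such that every $\cX(V_1,V_2)$ consists of matrices of rank at most $\rho$. Examples are $\sigma_r$, the tangential variety of the Segre product, and all joins of these.

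\begin{theorem} \label{thm:syzygies}
Let $\cX$ be a $\Delta$-variety of bounded rank and $p \geqslant 0$. There is an integer $N$, depending only on $\cX$ and $p$, such that
\[
\Tor_p^{k[V_1 \otimes \cdots \otimes V_m]} \big( k[\cX(V_1, \ldots, V_m)], \, k \big)
\]
vanishes in degrees greater than $N$, for all $m$ and all $V_1, \ldots, V_m$. In particular, the ideal of $\sigma_r$ is generated in degrees bounded by a function of $r$ alone.
\end{theorem}

Together with \cite{Snowden}, this shows that the $p$-th syzygies of $\cX$ form a finitely generated $\Delta$-module. Our proof gives no explicit value of $N$, and it uses characteristic 0 essentially.

The proof of Theorem \ref{thm:noetherian} has three stages. Geometrically, Section \ref{sec:local} treats tensors infinitesimally near a fixed pure tensor, Section \ref{sec:anchors} allows several moving pure tensors, and Section \ref{sec:main} lets them collide. As in \cite{LiYu, Zeng}, we compare a module with a better one, treat the difference as torsion, and enlarge the family of categories so that an induction closes.

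We borrow several other ideas. The two kinds of insertion are modelled on the two products in \cite{Sam1}. Lemma \ref{lem:higman} is Cohen's argument \cite{Cohen}, and its combination with a Reynolds operator appears in \cite{Draisma}. The reduction of supports in Proposition \ref{prop:criterion} is in the spirit of \cite{AZ}. The use of many disjoint determinants in Section \ref{sec:local} is adapted from the work of Razmyslov, Zubrilin and Kemer on polynomial identities; see \cite{KKR}. Section \ref{sec:anchors} is a variant of Kempf's collapsing \cite{Kempf}.

\section{Preliminaries}

In this section we enlarge the category above and collect the formal arguments used in all three stages.

\subsection{Some notations}
A \emph{frame} consists of finite dimensional spaces $V, R, Q$ and polynomial rings $\Lambda, \Lambda_0$ in finitely many variables. It defines a $k$-linear category with objects $(A,B)$ as before and morphism spaces
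\[
\bigoplus_{A \hookrightarrow A', \ B \hookrightarrow B'} \Lambda_0 \otimes \Lambda^{\otimes B'} \otimes R^{\otimes (A' \setminus A)} \otimes Q^{\otimes (B' \setminus B)} \otimes V^{\otimes (A' \times B' \setminus A \times B)}.
\]
Composition multiplies the polynomial factors and juxtaposes the others. So new rows carry \emph{labels} in $R$, new columns carry labels in $Q$, and new cells carry \emph{entries} in $V$. A module $M$ is again a linear functor, and $M(A,B)$ is a $\Lambda_0 \otimes \Lambda^{\otimes B}$-module. We call $|B|$ the \emph{width}. The rows and columns added by a morphism can be inserted in any order, and we use this constantly.

We also allow the rows to come in $r$ \emph{colours}. Then $A = A_1 \sqcup \cdots \sqcup A_r$, and injections preserve colours. Everything in this section holds with colours.

Put
\[
C(A) = \Lambda \otimes Q \otimes V^{\otimes A}, \qquad S(A,B) = C(A)^{\otimes B}, \qquad F(A,B) = \Lambda_0 \otimes R^{\otimes A} \otimes S(A,B).
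\]
We call $F$ the \emph{standard module}. The functor $S(A) = S(A,-)$ is the free twisted commutative algebra generated by $C(A)$ in width 1, and column insertion makes $M(A,-)$ an $S(A)$-module. Under Schur--Weyl duality $S(A)$ corresponds to the polynomial rings $\Sym(C(A) \otimes k^m)$, $m \geqslant 0$, and width corresponds to degree; see \cite{SS12}.

An \emph{ideal} $\fa$ is a family of ideals $\fa(A) \subseteq S(A)$ stable under bijections, multiplication by $\Lambda$, and insertion of rows with arbitrary entries. An ideal of a single $S(A)$ is \emph{defined on} $I \subseteq A$ if it is obtained from an ideal of $S(I)$ by inserting the remaining rows with arbitrary entries. Two examples will be used often.
\begin{itemize}
\item For $I \subseteq A$, the ideal $\fr_I$ is generated by the sign-isotypic parts of all $S(A,B)$ under the symmetric group $\fS_I$, acting on all columns simultaneously. A module has rank at most $\rho$ if it is annihilated by all $\fr_I$ with $|I| = \rho+1$. We always take $\rho \geqslant 1$.
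\item For $a,b \in A$, the ideal $\fd_{ab}$ is generated by $(1 - \tau_{ab})C(A)$, where $\tau_{ab}$ is the transposition.
\end{itemize}

If $M$ is finitely generated and $B$ is fixed, then $M(-,B)$ is a finitely generated $\FI_d$-module over $\Lambda_0 \otimes \Lambda^{\otimes B}$, where $d = \dim (R \otimes V^{\otimes B})$, with one copy of $\FI_d$ for each colour. Hence $M(-,B)$ is Noetherian \cite[Section 7.1]{SS17}.

\begin{lemma} \label{lem:higman}
If $V = k$, then $F$ is Noetherian.
\end{lemma}

\begin{proof}
Order the rows and columns, and choose bases of $R$ and $Q$. A monomial of $F$ consists of a monomial of $\Lambda_0$, a word in the basis of $R$ for each colour, and a word whose letters are pairs of a monomial of $\Lambda$ and a basis vector of $Q$. The lexicographic order is preserved by order-preserving insertions and by multiplication by monomials. By the lemmas of Dickson and Higman, the resulting divisibility relation is a well-quasi-order. The usual argument with leading monomials applies.
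\end{proof}

\subsection{Homology groups}
A \emph{column module} $Y$ is a family of $S(A)$-modules $Y(A,-)$, one for each $A$. No row insertions are required. Its Koszul complex is
\[
K_p(Y)(A,B) = \bigoplus_{J \subseteq B, \ |J| = p} C(A)^{\otimes J} \otimes \det(k^J) \otimes Y(A, B \setminus J),
\]
and we write $H_p(Y)$ for the homology. For a complex $Y$ we use the total complex, with cohomological degree $q$ counted as homological degree $-q$. These definitions make sense for any family of spaces in place of $C(A)$.

\begin{definition}
We say that $Y$ is \emph{tame} if for each $p$ there is an $m_p$ such that $H_p(Y)(A,B) = 0$ for all $A$ and all $B$ with $|B| > m_p$.
\end{definition}

\begin{lemma} \label{lem:formal}
The following statements hold.
\begin{enumerate}
\item If two terms of a short exact sequence of column modules or complexes are tame, so is the third. Direct summands of tame column modules are tame.
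\item If $Y$ has an exhaustive filtration $0 = Y_{-1} \subseteq Y_0 \subseteq \cdots$ with $\gr Y$ tame, then $Y$ is tame.
\item If $M$ is a finitely generated module and $M/L$ is a tame quotient, then $L$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) follow from long exact sequences. In (3), the sequence $H_1(M/L) \to H_0(L) \to H_0(M)$ shows that $L$ is generated in bounded width. In each width it is finitely generated, because $M(-,B)$ is Noetherian.
\end{proof}

\begin{lemma} \label{lem:change}
Let $C'(A) \to C(A)$ be linear maps.
\begin{enumerate}
\item Let $Y$ be a complex whose cohomology lies in a finite range of degrees independent of $(A,B)$. If $Y$ is tame over $C'$, then it is tame over $C$.
\item Let $Y$ be a column module that is tame over $C$. Suppose that for some $N$ independent of $A$, all products of $N$ elements of $C(A)$ lie in the ideal generated by the image of $C'(A)$ and the annihilator of $Y(A,-)$. Then $Y$ is tame over $C'$.
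\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $C' \to C$ only tensors the Koszul complex with an exterior algebra. So we may assume $C = C' \oplus C''$. There is a spectral sequence $H_p^{C''}(H_q^{C'}(Y)) \Rightarrow H^C_{p+q}(Y)$, which gives (1).

For (2), suppose that $H_{q'}^{C'}(Y)$ vanishes in large width for all $q' < q$. The spectral sequence shows that $H_q^{C'}(Y)$ is generated in bounded width. It is annihilated by $C'$ and by the annihilator of $Y$, hence by all products of $N$ columns. So it vanishes in large width.
\end{proof}

\subsection{Noetherian ideals}
An ideal $\fa$ does not depend on $R$ or $\Lambda_0$, and it extends from $Q$ to any $Q \otimes Q'$. We call $\fa$ \emph{Noetherian} if every finitely generated module annihilated by $\fa$ is Noetherian, for all choices of $R$ and $Q'$ and every tensor power $\Lambda_0$ of $\Lambda$.

\begin{proposition} \label{prop:criterion}
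The following are equivalent:
\begin{enumerate}
\item $\fa$ is Noetherian;
\item $F/\fa F$ is Noetherian for all the above choices;
\item every quotient of $F/\fa F$ is tame, for all the above choices.
\end{enumerate}
In this case every finitely generated module annihilated by $\fa$ is tame.
\end{proposition}

\begin{proof}
Assume (1), and let $M$ be finitely generated and annihilated by $\fa$. Then $K_\bullet(M)$ is a complex of modules: a new row also puts entries in the columns of $J$, and a new column is inserted into the factor $M$. Each term is finitely generated and annihilated by $\fa$. Hence $H_p(M)$ is finitely generated. Column insertion acts on it as zero, so it vanishes in large width. This proves the last assertion, and so (3). Lemma \ref{lem:formal}(3) gives (3) $\Rightarrow$ (2).

Assume (2). It suffices to treat a module $M$ annihilated by $\fa$ and generated by one element $g \in M(A_0,B_0)$. We use induction on $|B_0|$, for all the choices at once. If $B_0$ is empty, take $F/\fa F$ with row labels $R \oplus k^{A_0}$. The part in which each new label occurs exactly once is a subquotient, and it maps onto $M$.

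Otherwise choose a column $* \in B_0$. The shift $M(-, - \sqcup *)$ is a module with row labels $R \otimes V$ and scalars $\Lambda_0 \otimes \Lambda$. Let $M'$ be its submodule generated by $g$. Then $M$ is a quotient of the module
\[
P(A,B) = \bigoplus_{j \in B} M'(A, B \setminus j).
\]
For a submodule $L \subseteq P$ and $T \subseteq B$, put
\[
L_T(A,B) = \{ x_* \mid x \in L(A, B \sqcup *), \ x_j = 0 \text{ for all } j \in B \setminus T \}.
\]
Then $\bigoplus_T L_T$ is a submodule of $(A,B) \mapsto M'(A,B) \otimes (k^2)^{\otimes B}$. The latter has an extra factor $k^2$ in its column labels, and it is Noetherian by induction.

It remains to show that $L \subseteq L'$ are equal if $L_T = L'_T$ for all $T$. Take $0 \neq x \in L'$. Call one index with nonzero component $*$, and let $T$ be the set of the other such indices. Subtracting an element of $L$, we can remove the component at $*$ without creating a new one. By induction on the number of nonzero components, $x \in L$.
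\end{proof}

\subsection{Torsion theory} \label{subsec:torsion}
Suppose we are given the following data, compatibly with bijections and row insertions.
\begin{itemize}
\item For each row $a$, an ideal $\fe_a$ defined on $\{a\}$ and generated in width 1.
\item For each $i$ in a finite set, ideals $\ff^i_I$ defined on $I$ and generated in a single width, where $I$ runs over the sets of rows of a prescribed size and colour.
\end{itemize}
An \emph{$i$-test} is a morphism that inserts a set $I$ of new rows, with any labels and entries, and then multiplies by an element of $\ff^i_I$ of the generating width. An element is \emph{torsion} if, for some $c$, it is killed by every composite consisting of $c$ tests of each kind. The span of these composites does not depend on the order of the tests. A module is torsion if all its elements are.

\begin{lemma} \label{lem:torsion}
Let $M$ be a finitely generated torsion module annihilated by a fixed power of each $\fe_a$. Then $M$ has a finite filtration in which each factor is generated by one element $g$ such that
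\begin{enumerate}
\item for some $i$, all $i$-tests kill $g$;
\item $\fe_a g = 0$ for every row $a$ of $g$.
\end{enumerate}
If moreover $\ff^i_I \subseteq \fe_a$ for all $a \in I$, then this factor is annihilated by all $\ff^i_I$.
\end{lemma}

\begin{proof}
We may assume that $M$ is generated by an element $g$ killed by all composites of $c_i$ tests of kind $i$, and use induction on $\sum c_i$. If the sum is zero then $g = 0$. Otherwise choose $i$ with $c_i > 0$. The submodule generated by the images of $g$ under $i$-tests is generated by finitely many of them, and the induction applies to these. In the quotient, (1) holds.

Now let $\fe$ be the sum of the $\fe_a$ over the rows of $g$. The submodules generated by $\fe^t g$ are finitely generated and vanish for large $t$. Their generators satisfy (1), and satisfy (2) modulo the next submodule. Refining gives the filtration.

Finally, apply an element of $\ff^i_I$ to an image of $g$ under some insertion. If $I$ meets the rows of $g$, the result is zero by (2). If not, we can reorder the insertions so as to begin with an $i$-test, and the result is zero by (1).
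\end{proof}

\section{Local modules} \label{sec:local}

In this section $V = k \oplus E$ and there is one colour. We call the modules for such a frame \emph{local}. Fix a basis of $E$. A \emph{slot} is a pair $\sigma = (j, \omega)$ of a column and a basis vector. We write $e_{a\sigma}$ for the entry $\omega$ in the cell $(a,j)$, and we do not write the entry $1 \in k$. Factors in $R, Q, \Lambda, \Lambda_0$ play no role in the computations and are suppressed. Thus $F(A,B)$ is spanned by the monomials in the $e_{a\sigma}$ with at most one factor in each cell.

Let $\fe_a$ be the ideal generated by the columns having a factor in row $a$. Let $\Delta_I$ be the ideal generated by the elements
\[
\det (e_{a\sigma})_{a \in I, \, \sigma \in \Sigma} \cdot \mu
\]
of width $|I|$, where $\Sigma$ contains one slot from each column and $\mu$ is a monomial in the rows outside $I$. By Laplace expansion, $\Delta_I \subseteq \Delta_{I'}$ for $I' \subseteq I$. In particular $\Delta_I \subseteq \fe_a$ for $a \in I$.

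\begin{theorem} \label{thm:local}
For $d \geqslant 1$ and $s \geqslant 0$, the ideal $\fa_{d,s} = \sum_a \fe_a^{d+1} + \sum_{|I| = s+1} \Delta_I$ is Noetherian.
\end{theorem}

For $s = 0$ this follows from Lemma \ref{lem:higman} and Proposition \ref{prop:criterion}. For $s \geqslant 1$ put $\fe_I = \sum_{a \in I} \fe_a$ and
\[
\fa_{d,s,w} = \fa_{d,s} + \sum_{|I| = s} \Delta_I \fe_I^{w+1}.
\]
Then $\fa_{d,s,-1} = \fa_{d,s-1}$ and $\fa_{d,s,sd} = \fa_{d,s}$. So we fix $w \geqslant 0$, assume that $\fa_{d,s,w-1}$ is Noetherian, and prove that $\fa = \fa_{d,s,w}$ is Noetherian. Torsion refers to the single kind of test given by $\ff_I = \Delta_I \fe_I^w$ with $|I| = s$. Fix a quotient $M = F/L$ with $L \supseteq \fa F$. We must show that $M$ is tame.

\subsection{Loops}
Replace $V$ by $\widetilde V = \Sym^{\leqslant d} E$, and denote the new objects by $\widetilde S$ and $\widetilde F$. A cell may now contain up to $d$ factors. We call it a \emph{loop} if it contains at least two. The \emph{loop count} of a monomial is the sum, over its nonempty cells, of the number of factors minus one. Let $\fl$ be the ideal generated by the columns containing a loop, so that $\widetilde S/\fl = S$.

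Let $\fb_0 \subseteq \widetilde S$ be spanned by the monomials of degree greater than $d$ in some row, and by the multiples of $(s+1)$-minors of the matrix $(e_{a\sigma})$ that have degree at most $d$ in each row. Let $\fb$ be spanned by $\fb_0$ and by the products, of degree at most $d$ in each row, of an $s$-minor with a monomial having at least $w+1$ factors in the rows of that minor. Both are ideals. Define
\[
N = \widetilde F / (\fb \widetilde F + \widetilde L),
\]
where $\widetilde L$ is the submodule of $\widetilde F$ generated by $L$. Restricting to insertions without loops, we get a map of local modules $M \to N$.

\begin{lemma} \label{lem:invariants}
The ideal $\fb_0$ is Noetherian.
\end{lemma}

\begin{proof}
Let $W = k^s$ and
\[
P(A,B) = \Lambda_0 \otimes (R \otimes \Sym^{\leqslant d} W)^{\otimes A} \otimes (\Lambda \otimes \Sym(W^* \otimes E) \otimes Q)^{\otimes B}.
\]
We view its elements as polynomials in covectors $\xi_a$ and vectors $x_\sigma$. By the two fundamental theorems of invariant theory for $\GL(W)$, the map $e_{a\sigma} \mapsto \langle \xi_a, x_\sigma \rangle$ identifies $\widetilde F/\fb_0 \widetilde F$ with $P^{\GL(W)}$. On the other hand, $P$ is the standard module of a frame with entry space $k$. So it is Noetherian by Lemma \ref{lem:higman}.

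Let $Z$ be a submodule of $\widetilde F/\fb_0 \widetilde F$, and let $Z'$ be the submodule of $P$ that it generates. Then $Z'$ is spanned by products $zg$, where $z \in Z$ and $g$ is a polynomial in the $x_\sigma$ and in the $\xi_a$ of new rows. The Reynolds operator sends $zg$ to $zg'$, where $g'$ is a polynomial in the $e_{a\sigma}$ with $a$ new. So $zg' \in Z$. Hence $Z = (Z')^{\GL(W)}$, and ascending chains of submodules $Z$ stabilize. Now apply Proposition \ref{prop:criterion}.
\end{proof}

\begin{lemma} \label{lem:exchange}
Modulo $\fb_0$, a product of $(s+1)(2d+1)$ monomial columns, each containing a loop, is a linear combination of monomials of smaller loop count.
\end{lemma}

\begin{proof}
We may assume that all rows have degree at most $d$. Choose a loop $(a_j,j)$ in each column, and a factor $e_{a_j \sigma_j}$ in it. Draw an arrow $j \to j'$ if $j' \neq j$ and row $a_j$ has a factor in column $j'$. All outdegrees are at most $d$, so the underlying graph is $(2d+1)$-colourable. It therefore has an independent set $J$ of size $s+1$.

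The rows $a_j$ with $j \in J$ are distinct. The minor $\det(e_{a_j \sigma_{j'}})_{j,j' \in J}$ rewrites our monomial in terms of monomials in which some factors have moved from loops to empty cells.
\end{proof}

Let $N_t \subseteq N$ be spanned by the monomials of loop count at most $t$. Then $N_0$ is the image of $M$. The loop count is additive over cells, so $\gr N$ is again a quotient module of $\widetilde F$. Its positive part is $\gr_+ N = \fl \cdot \gr N$.

\begin{lemma} \label{lem:N0}
The local module $N_0$ is tame.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:invariants} and Proposition \ref{prop:criterion}, $N$ is tame over the enlarged column space. By Lemma \ref{lem:exchange} and induction on the loop count, every product of $(s+1)(2d+1)$ columns lies in the ideal generated by $\fb_0$ and the columns without loops. So $N$ is tame over $C$ by Lemma \ref{lem:change}(2). By Lemma \ref{lem:formal}, it remains to show that $\gr_+ N$ is tame over $C$.

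We claim that $\gr_+ N$ is annihilated by $f_1 \cdots f_{d+1}$ whenever $f_l \in \ff_{I_l} \subseteq S(A)$ and the sets $I_l$ are disjoint. We may assume that each $f_l$ is a determinant times a monomial. Apply the product to a monomial $x$ with a factor $e_{a\sigma}$ in a loop. If some row in $I_l$ has a factor outside the columns of $f_l$, the result lies in $\fb \widetilde F$. The same is true if row $a$ has degree greater than $d$.

Otherwise $a$ lies in no $I_l$, and for some $l$ row $a$ has no factor in the columns of $f_l$. Enlarge the determinant of $f_l$ by the row $a$ and the slot $\sigma$. This $(s+1)$-minor rewrites the result in terms of monomials in which row $a$ has traded $\sigma$ for a slot of that determinant. These have smaller loop count, which proves the claim.

By Lemma \ref{lem:exchange}, a power of $\fl$ annihilates $\gr N$. The factors $\fl^t \gr N/\fl^{t+1} \gr N$ with $t \geqslant 1$ are finitely generated and annihilated by $\fl + \fa$, and they are torsion by the claim. By Lemma \ref{lem:torsion}, they have finite filtrations whose factors are finitely generated and annihilated by $\fl + \fa_{d,s,w-1}$. This ideal of $\widetilde S$ is Noetherian by Proposition \ref{prop:criterion}, since the corresponding quotient of $\widetilde F$ is $F/\fa_{d,s,w-1}F$, with the same submodules. So these factors are tame over the enlarged column space. As $\fl$ annihilates them, they are tame over $C$ by Lemma \ref{lem:change}(2).
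\end{proof}

\subsection{Cramer's rule}

\begin{lemma} \label{lem:cramer}
The kernel of $M \to N$ is torsion.
\end{lemma}

\begin{proof}
Let $x \in F(A,B)$ lie in $\fb \widetilde F + \widetilde L$. Up to linear combinations, a composite of $c$ tests multiplies $x$ by $f_1 \cdots f_c \, \nu$. Here $f_l \in \ff_{I_l}$ is an $s \times s$ determinant times a monomial in $w$ further columns, and it occupies new rows $I_l$ and new columns $B_l$. The monomial $\nu$ occupies the new cells outside the blocks $I_l \times B_l$.

If $\nu$ has a factor in a row of some $I_l$, or more than $d|A|$ factors in the rows of $A$, the result lies in $\fa F$. Otherwise $\nu$ avoids all but $d|A|$ of the sets $B_l$. It therefore suffices to prove
\[
f_1 \cdots f_t \, x \in L \qquad \text{for } t = d|A||B|.
\]

For a slot $\tau$ of the determinant in $f_l$ and a slot $\sigma$ of $B$, let $f_l[\tau \to \sigma]$ be obtained from $f_l$ by replacing $\tau$ with $\sigma$. For $a \in A$ put
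\[
\theta_l(e_{a\sigma}) = \sum_\tau e_{a\tau} \, f_l[\tau \to \sigma].
\]
Up to sign, $e_{a\sigma} f_l - \theta_l(e_{a\sigma})$ is obtained from $f_l$ by enlarging its determinant by the row $a$ and the slot $\sigma$. Hence
\begin{equation} \label{eq:cramer}
\theta_l(e_{a\sigma}) \, y \equiv e_{a\sigma} f_l \, y \pmod{\Delta_{I_l \cup \{a\}} F}
\end{equation}
for every monomial $y$ such that $e_{a\sigma} y$ has no loops and $y$ has no factor in the rows $I_l$ or the columns $B_l$.

For a monomial $y = y_1 \cdots y_n$ of $\widetilde F(A,B)$, written as a product of variables, define $\Theta(y)$ to be the average of
\[
\prod_{h=1}^n \theta_{\iota(h)}(y_h) \prod_{l \notin \mathrm{im}\, \iota} f_l
\]
over all injections $\iota \colon [n] \to [t]$. Extend $\Theta$ linearly. Different factors of $y$ use different blocks, so $\Theta(y)$ has no loops and lies in $F$. We make three observations.

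(i) We have $\Theta(x) \equiv f_1 \cdots f_t \, x$ modulo $\fa F$. This follows by applying \eqref{eq:cramer} to one factor at a time.

(ii) We have $\Theta(\widetilde L) \subseteq L$. Indeed, $\widetilde L(A,B)$ is spanned by products $zg$, where $z \in L(A_0,B_0)$ for some $A_0 \subseteq A$ and $B_0 \subseteq B$, and $g$ is a monomial in the cells outside $A_0 \times B_0$. Use \eqref{eq:cramer} to undo the substitutions in the factors of each monomial of $z$. This gives $\Theta(zg) \equiv z \, \Theta(g)$ modulo $\fa F$. Since $\Theta(g)$ has no loops and avoids $A_0 \times B_0$, the element $z \, \Theta(g)$ is the image of $z$ under a morphism of the local category. So it lies in $L$.

(iii) We have $\Theta(\fb \widetilde F) \subseteq \fa F$. Indeed, $\Theta$ moves the factors in the rows of $A$ to pairwise distinct new columns. A row of degree greater than $d$ therefore gives an element of $\fe_a^{d+1}F$. For a minor on rows $I$ times a monomial, number the factors in each term of the minor by their slots. For each $\iota$, multilinearity of the determinant then gives a combination of minors on the rows $I$ whose slots lie in distinct columns containing no other factor. The result lies in $\Delta_I F$. If the monomial has $w+1$ factors in the rows $I$, the result lies in $\Delta_I \fe_I^{w+1} F$.

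Together these give $f_1 \cdots f_t \, x \in L$.
\end{proof}

\begin{proof}[A proof of Theorem \ref{thm:local}]
By Lemmas \ref{lem:N0} and \ref{lem:formal}(3), the kernel of $M \to N_0$ is finitely generated. By Lemmas \ref{lem:cramer} and \ref{lem:torsion}, it has a finite filtration with finitely generated factors annihilated by $\fa_{d,s,w-1}$. These are tame by the induction hypothesis. So $M$ is tame, and Proposition \ref{prop:criterion} applies.
\end{proof}

Theorem \ref{thm:local} also holds with $r$ colours. Indeed, summing over all colourings turns a coloured module into an uncoloured one with row labels $R \otimes k^r$.

\section{Modules with anchors} \label{sec:anchors}

In this section $\Lambda = \Lambda_0 = k$, the rows have $r$ colours, and $Q = Q_0 \otimes V^{\otimes r}$. We regard the $i$-th factor $V$ of $Q$ as the entry in an extra row $0_i$, the \emph{anchor} of colour $i$. Thus $\fd_{0_i a}$ is defined for $a \in A_i$. Put $n_i = |A_i|$. Given $\rho \geqslant 1$ and $d_1, \ldots, d_r \geqslant 0$, let
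\[
\fa = \sum_{i} \sum_{I \subseteq A_i, \ |I| = \rho+1} \fr_I \ + \ \sum_i \sum_{a \in A_i} \fd_{0_i a}^{\, d_i + 1}.
\]

\begin{theorem} \label{thm:anchors}
The ideal $\fa$ is Noetherian.
\end{theorem}

We use induction on $\sum_i (d_i+1)$, for all $r$ and $Q_0$ at once. The case $r = 0$ is contained in Lemma \ref{lem:higman}. In the torsion theory of Section \ref{subsec:torsion}, the ideal attached to a row $a \in A_i$ is now $\fd_{0_i a}$, and the $i$-tests are given by $\ff^i_{\{a\}} = \fd_{0_i a}^{\, d_i}$.

\begin{lemma} \label{lem:small}
Every finitely generated torsion module annihilated by $\fa$ is tame.
\end{lemma}

\begin{proof}
Consider a factor as in Lemma \ref{lem:torsion} whose generator is killed by the $i$-tests. If $d_i \geqslant 1$, the factor is annihilated by all $\fd_{0_i a}^{\, d_i}$, and the induction hypothesis applies.

If $d_i = 0$, insertion of a row of colour $i$ acts as zero. So the factor lives on a single value of $n_i$. We regard it as a module with $r-1$ colours, with $Q_0$ replaced by $Q_0 \otimes V^{\otimes (n_i+1)}$. This does not change its Koszul complex, and the induction hypothesis applies again.
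\end{proof}

Fix a quotient $M = F/L$ with $L \supseteq \fa F$. We must show that $M$ is tame.

\subsection{Sheafification}
Let $X = \Proj \Sym V$, and let $\cK$ be the kernel of $V \otimes \cO \to \cO(1)$. Put $X_B = X^{[r] \times B}$. On a power of $X$, the twist $(c)$ means the twist by $\cO(c)$ in every factor. Mapping the entry of the $i$-th anchor to the $i$-th copy of $\cO(1)$ gives a quotient
\[
\cC(A) = Q_0 \otimes V^{\otimes A} \otimes \cO(1)
\]
of $C(A) \otimes \cO$ on $X^r$. On $X_B$ let $\cF(A,B) = R^{\otimes A} \otimes \cC(A)^{\boxtimes B}$, and let $\cN(A,B)$ be its quotient by the subsheaf generated by $L(A,B)$.

In a cell $(a,j)$ with $a \in A_i$, the symbol $\cK$ refers to the factor $(i,j)$ of $X_B$. The image of $(1-\tau_{0_i a})C(A) \otimes \cO$ in $\cC(A)$ is the subsheaf whose entry in row $a$ lies in $\cK$. Therefore:
\begin{equation} \label{eq:jets}
\text{a section with $d_i+1$ entries in $\cK$ in one row of colour $i$ is zero in $\cN$.}
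\end{equation}

A morphism $(A,B) \to (A',B')$ induces a map from the pullback of $\cN(A,B)$ to $\cN(A',B')$. Let $Y(A,B)$ be the total \v{C}ech complex of $\cN(A,B)$ for the standard affine covers of the factors of $X_B$. Then $Y$ is a complex of modules annihilated by $\fa$, and there is a map $M \to H^0(Y)$.

\begin{lemma} \label{lem:generic}
The kernel and cokernel of $M \to H^0(Y)$ are torsion, and so is $H^q(Y)$ for $q > 0$.
\end{lemma}

\begin{proof}
Fix $(A,B)$, and write $\cF$ and $\cN$ for the sheaves on $X_B$. By Serre's vanishing theorem, for large $c$ the sheaf $\cN(c)$ has no higher cohomology, and
\[
H^0(\cN(c)) = H^0(\cF(c)) \big/ L(A,B) \cdot H^0(\cO(c)).
\]
Let $\varphi \colon (A,B) \to (A',B')$ be a composite of $c$ tests of each kind. By linearity we may write $\varphi = u \otimes \varphi'$, where $u \in (V^{\otimes rc})^{\otimes B}$ records the entries of the new rows in the old columns. Let $\bar u \in H^0(\cO(c))$ be the image of $u$.

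Keep $\varphi'$ fixed and let $u$ vary. We obtain a map
\[
F(A,B) \otimes (V^{\otimes rc})^{\otimes B} \to M(A',B').
\]
For a new row $a$ of colour $i$, the part $\varphi'$ already supplies $d_i$ columns in $\fd_{0_i a}$. So the map is unchanged if we apply $\tau_{0_i a}$ in any one old column. Hence it factors through the quotient in which each anchor is symmetrized with the $c$ new rows of its colour, in each old column separately. That quotient is $H^0(\cF(c))$. The map also kills $L(A,B)$. Thus it induces
\[
\psi \colon H^0(\cN(c)) \to M(A',B')
\]
with $\varphi(x) = \psi(\bar x \bar u)$, where $\bar x \in H^0(\cN)$ is the image of $x \in M(A,B)$. So $\varphi$ kills the kernel of $M \to H^0(Y)$.

By \eqref{eq:jets}, the sheaf map induced by $\varphi$ depends on the entry of a new row in an old column only through its image in $\cO(1)$. So it factors through $\bar u \colon \cN \to \cN(c)$, and $\varphi$ kills higher cohomology. On $H^0(\cN(c))$ the second map of this factorization is $\psi$ followed by $M \to H^0(Y)$, as one sees on $H^0(\cF(c))$. So $\varphi$ maps $H^0(\cN)$ into the image of $M(A',B')$.
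\end{proof}

\subsection{The associated local module}
Filter $\cC$ and $\cF$ by the number of entries lying in $\cK$, and give $\cN$ the quotient filtration. It is finite for each $(A,B)$. Put $E = \bigwedge^2 V$, and recall the Koszul surjection $E \otimes \cO(-1) \to \cK$.

Let $F^{\mathrm{loc}}$ be the standard local module with $r$ colours, entry space $k \oplus E$, labels $R$ and $Q_0$, and $\Lambda = (\Sym V)^{\otimes r}$. For $(i,j) \in [r] \times B$ define a grading $\deg_{ij}$ on it: take the degree in the $i$-th factor of $\Lambda$ in column $j$, and add twice the number of entries from $E$ in column $j$ and rows of colour $i$. The \emph{main strand} is the part where $\deg_{ij} = n_i + 1$ for all $(i,j)$.

A column in the main strand with $h$ such entries has polynomial degree $n_i+1-2h$. This matches the surjection
\[
E^{\otimes h} \otimes \cO(n_i+1-2h) \to \cK^{\otimes h} \otimes \cO(n_i+1-h)
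\]
onto the corresponding factor of a summand of $\gr \cC(A)$. We thus get a map from $F^{\mathrm{loc}}(A,B)$ to the direct sum of the spaces of sections of all line bundle twists of $\gr \cN(A,B)$, under which the main strand goes to the trivial twist. Let $G(A,B)$ be its image.

Row and column insertions on $\cN$ respect the filtrations, so $G$ is a quotient module of $F^{\mathrm{loc}}$. By the surjections above, the sheaf associated with its main strand is $\gr \cN$. By \eqref{eq:jets}, $G$ is annihilated by $\fe_a^{d_i+1}$ for $a \in A_i$.

The module $G$ is also annihilated by $\Delta_I$ for $I \subseteq A_i$ with $|I| = \rho+1$. Indeed, the generators of $\Delta_I$ are sign-isotypic under $\fS_I$, taking isotypic parts commutes with $\gr$, and $\fr_I$ annihilates $\cN$. Any $r\rho+1$ rows contain $\rho+1$ of the same colour. So $G$ is annihilated by the Noetherian ideal $\fa_{d, r\rho}$ of Theorem \ref{thm:local}, where $d = \max(1, d_1, \ldots, d_r)$.

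Let $U(A)$ be the main strand of the local column space. Its elements need not lift to $C(A)$, so we single out some that do. Let $C'(A)$ have a basis of symbols, each consisting of a basis vector of $Q_0$ and, for each colour $i$, of
\begin{itemize}
\item disjoint pairs $(a_1,b_1), \ldots, (a_h,b_h)$ of rows in $A_i$,
\item basis vectors $\omega_1, \ldots, \omega_h$ of $E$,
\item a monomial $u \in \Sym^{n_i+1-2h} V$.
\end{itemize}
Map $C'(A)$ to $C(A)$ by placing the skew tensor $\omega_l$ in the rows $(a_l,b_l)$, and the symmetric tensor $u$ in the anchor and the remaining rows of colour $i$. As a section of $\cC(A)$, the result lies in the filtration step given by the total number of pairs. With a suitable sign convention, its class in $\gr \cC(A)$ is the image of the product over all colours of
\begin{equation} \label{eq:differences}
u \prod_{l=1}^h (e_{a_l \omega_l} - e_{b_l \omega_l}).
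\end{equation}
This product defines a map $C'(A) \to U(A)$.

\begin{lemma} \label{lem:differences}
There is an $N$, independent of $A$, such that modulo $\sum_i \sum_{a \in A_i} \fe_a^{d_i+1}$ every product of $N$ elements of $U(A)$ is a combination of products having a factor in the image of $C'(A)$.
\end{lemma}

\begin{proof}
Consider columns whose part of colour $i$ is a polynomial $u$ times some differences $e_{a\omega} - e_{b\omega}$ and some \emph{single} factors $e_{a\omega}$, all in distinct rows. Monomial columns have this form. Fix $i$, and let $h_j$ be the number of differences and single factors of colour $i$ in column $j$.

If $\sum_j h_j > d_i n_i$, the product vanishes modulo the given ideal. Otherwise at most $2d_i(d_i+1)$ columns satisfy both $h_j > 0$ and $2(d_i+1)h_j \geqslant n_i$. Call the other columns \emph{light}.

Suppose that $d_i+1$ light columns each have a single factor of colour $i$. Together they involve fewer than $n_i$ rows of that colour, so they all avoid some row $b \in A_i$. In each of them, rewrite one single factor as $e_{a\omega} = (e_{a\omega} - e_{b\omega}) + e_{b\omega}$, and expand. The term using $e_{b\omega}$ in every column lies in $\fe_b^{d_i+1}$. The other terms have the same form as before, with the same $h_j$ and more differences.

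This process stops, and it does not affect the other colours. Afterwards, for each $i$, at most $2d_i(d_i+1) + d_i$ columns have a single factor of colour $i$. If $N$ exceeds the sum of these numbers, some column has the form \eqref{eq:differences} in every colour.
\end{proof}

For a module or complex $Z$, let $Z_{\geqslant n}$ be the subobject that equals $Z$ when all $n_i \geqslant n$ and is zero otherwise.

\begin{proposition} \label{prop:cech}
For large $n$, the complex $Y_{\geqslant n}$ is tame and has only finitely many nonzero cohomology modules.
\end{proposition}

\begin{proof}
Grade $C'(A)$ by the number of pairs. The Koszul complex of $Y$ over $C'$ then has a filtration, finite at each $(A,B)$. Its associated graded is the Koszul complex of $\gr Y$, with $C'$ acting through $U$. By Lemma \ref{lem:change}(1), it suffices to prove both assertions for $\gr Y$ over $C'$. The complex $\gr Y$ is the main strand of the tensor product of $G$ with one \v{C}ech complex of $P = \Sym V$ for each $(i,j) \in [r] \times B$.

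Let $\Gamma = (P \to \bigoplus_v P_v \to \cdots)$ be the augmented \v{C}ech complex, which computes local cohomology at the origin. The cone of the projection $\Gamma \to P$ has $P$ as a subcomplex, with quotient $\Gamma[1]$. It maps quasi-isomorphically to the \v{C}ech complex, compatibly with the maps from $P$. All these complexes are bounded and flat, so we may replace each \v{C}ech complex by this cone.

Filter by the number of factors $\Gamma[1]$. The graded pieces are the main strands of the complexes
\[
(G \otimes_{P_J} \Gamma_J)[\,|J|\,], \qquad J \subseteq [r] \times B,
\]
where $P_J = P^{\otimes J}$ and $\Gamma_J = \Gamma^{\otimes J}$. Column insertion does not change $J$.

Fix $J$, and let $B_0$ be the set of columns occurring in it. Regard the shift $G' = G(-, B_0 \sqcup -)$ as a local module with row labels $R \otimes (k \oplus E)^{\otimes B_0}$ and scalars $\Lambda^{\otimes B_0}$. It is finitely generated and annihilated by $\fa_{d,r\rho}$. By Theorem \ref{thm:local} and Proposition \ref{prop:criterion}, the module
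\[
T = \Tor^{P_J}_*(G', k)
\]
is finitely generated and tame. Its Koszul complex respects the gradings. So the part of $T$ that lies in the main strand in all columns outside $B_0$ is tame over $U$. By Lemmas \ref{lem:differences} and \ref{lem:change}(2), it is tame over $C'$.

Up to a shift, $\Gamma_J$ is a flat resolution of the top local cohomology module $\Omega_J$ of $P_J$, which lies in negative degrees for every $\deg_{ij}$ with $(i,j) \in J$. So up to a shift, $G' \otimes_{P_J} \Gamma_J$ is quasi-isomorphic to the Koszul complex of $G' \otimes_k \Omega_J$ on the elements $v \otimes 1 - 1 \otimes v$, where $v$ runs over the variables of $P_J$. Filter $\Omega_J$ by its submodules of total degree at least $-t$. The associated graded complex is bounded, with homology $T \otimes_k \Omega_J$. By Lemma \ref{lem:formal}, the main strand of $G' \otimes_{P_J} \Gamma_J$ is tame over $C'$. Summing over all positions of $B_0$ in $B$ preserves this, since it only shifts the widths in Koszul homology by $|B_0|$.

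It remains to bound $|J|$. Take $J = \{i\} \times B_0$ with $|B_0| = 2d_i+1$. The module $T$ is finitely generated and killed by the variables of $P_J$. Inserting a row of colour $i$ either acts as zero or raises $\sum_{j \in B_0} \deg_{ij}$ by at most $2d_i$. The other operations do not change this sum. So there is a constant $c_i$ such that
\[
\sum_{j \in B_0} \deg_{ij} \leqslant c_i + 2 d_i n_i
\]
on $T$, and hence on $T \otimes_k \Omega_J$. If $n_i \geqslant c_i$, this is less than $(2d_i+1)(n_i+1)$. Then $G \otimes_{P_J} \Gamma_J$ is acyclic in every multidegree with $\deg_{ij} = n_i+1$ for all $j \in B_0$. Tensoring with further factors $\Gamma$ preserves this.

Thus for $n \geqslant \max c_i$, only the sets $J$ with $|J| \leqslant \sum_i 2d_i$ contribute. These fall into finitely many classes under relabelling of columns, and both assertions follow.
\end{proof}

\begin{proof}[A proof of Theorem \ref{thm:anchors}]
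We first note that $H^q(Y)(-,B)$ is finitely generated under row insertion, for each $B$. Under Schur--Weyl duality in the rows, $\cN(-,B)$ corresponds to a quotient of a vector bundle tensored with $\Sym(\bigoplus_i W_i \otimes R \otimes V^{\otimes B})$. Only Schur functors of $W_i$ with at most $\dim(R \otimes V^{\otimes B})$ rows occur, so we may fix $W_i$ of that dimension. The assertion then follows from the finiteness of coherent cohomology for projective morphisms.

Choose $n$ as in Proposition \ref{prop:cech} and put $Y' = Y_{\geqslant n}$. Suppose that the top cohomology $H^q(Y')$ has $q > 0$. Then $H_0(H^q(Y')) = H_{-q}(Y')$, so $H^q(Y')$ is generated in bounded width and hence is finitely generated. It is tame by Lemmas \ref{lem:generic} and \ref{lem:small}. So the truncation $\tau_{<q}Y'$ is tame. Repeating the argument, we find that $H^0(Y')$ is tame and finitely generated.

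The cokernel of $M_{\geqslant n} \to H^0(Y')$ is finitely generated and torsion, hence tame. So the image is tame. By Lemma \ref{lem:formal}(3) the kernel is finitely generated, and being torsion it is tame. Thus $M_{\geqslant n}$ is tame. Finally $M/M_{\geqslant n}$ is finitely generated and torsion, so $M$ is tame. Now apply Proposition \ref{prop:criterion}.
\end{proof}

\section{A degree bound for syzygies} \label{sec:main}

In this section there is one colour, $Q = \Lambda = \Lambda_0 = k$, and $R$ is arbitrary.

Fix $A$, and view $M(A,-)$ as a module over $\Sym(C(A) \otimes k^m)$ by Schur--Weyl duality. A closed point of the spectrum of this ring is a tuple $u = (u_1, \ldots, u_m)$ of vectors in $C(A)^*$. The ideal $\fd_{ab}$ vanishes at $u$ if and only if $\tau_{ab}$ fixes $u$. This defines an equivalence relation on $A$, whose classes we call the \emph{blocks} of $u$. We say that $M$ has \emph{at most $r$ blocks} if, for all $A$ and $m$, every point of its support does.

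\begin{lemma} \label{lem:ramsey}
For each $\rho$ there is an $r$ such that every module of rank at most $\rho$ has at most $r$ blocks.
\end{lemma}

\begin{proof}
Let $u$ lie in the support, and let $H \subseteq \fS_A$ be its stabilizer. A general vector $y$ in the span of the $u_j$ also has stabilizer $H$. For $|I| = \rho+1$, the vanishing of $\fr_I$ at $u$ gives
\[
\sum_{g \in \fS_I} \sgn(g) (gy)^{\otimes t} = 0 \qquad \text{for all } t \geqslant 0.
\]
Evaluations of polynomials at distinct points are linearly independent. Hence $H \cap \fS_I$ contains an odd permutation.

Order $A$, and colour each $I$ by the order pattern of one such permutation. By Ramsey's theorem, for large $r$ every set of $r+1$ rows contains a large homogeneous subset $A'$. Choose $A'' \subseteq A'$ of size $\rho+2$ so that at least $\rho$ elements of $A'$ lie before, after and between consecutive elements of $A''$.

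For $a < b < c$ in $A''$, there are then $g, h \in H$ such that $b$ is the largest point moved by $g$ and the smallest point moved by $h$, with $g(b) = a$ and $h(b) = c$. Their commutator is a $3$-cycle on $\{a,b,c\}$. So $H$ contains the alternating group of $A''$. It also contains an odd permutation of $A''$, hence all of $\fS_{A''}$. Thus two of the $r+1$ rows lie in the same block.
\end{proof}

\begin{lemma} \label{lem:uniform}
If $M$ is finitely generated and has at most $r$ blocks, then there is a $D \geqslant 1$ such that $\prod_{\{a,b\} \subseteq I} \fd_{ab}^D$ annihilates $M(A,-)$ for all $A$ and all $I \subseteq A$ with $|I| = r+1$.
\end{lemma}

\begin{proof}
For fixed $A$, the $S(A)$-module $M(A,-)$ is finitely generated. The Schur functors of $k^m$ occurring in it therefore have a bounded number of rows, and one large value of $m$ suffices to test annihilation. The product of the $\fd_{ab}$ vanishes on the support, so the Nullstellensatz gives an exponent for this $A$.

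Suppose the generators of $M$ have at most $n$ rows. The ideal is defined on $I$, so the rows outside $I$ and outside the generator can be inserted last. Hence only the sets with $|A| \leqslant n+r+1$ need to be considered.
\end{proof}

\begin{proposition} \label{prop:tame}
Every finitely generated module of finite rank is tame.
\end{proposition}

\begin{proof}
Let $M$ have rank at most $\rho$. By Lemma \ref{lem:ramsey} it has at most $r$ blocks for some $r$. We use induction on $r$, for all $R$ at once. If $r = 0$, then $M$ lives on $A = \emptyset$, and Theorem \ref{thm:anchors} with no colours applies.

Let $r \geqslant 1$, and take $D$ as in Lemma \ref{lem:uniform}. For a colouring $\pi \colon A \to [r]$, let $\fd_\pi$ be the sum of the $\fd_{ab}^D$ with $\pi(a) = \pi(b)$. Put
\[
N(A,-) = \bigoplus_{\pi \colon A \to [r]} M(A,-)/\fd_\pi M(A,-).
\]
The summands form a finitely generated coloured module. Fix the set of colours that occur, and designate one row of each as its anchor. This gives a finitely generated module annihilated by the ideal of Theorem \ref{thm:anchors}, with all $d_i = D-1$. Hence $N$ is tame as a column module.

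We regard $N$ as an uncoloured module by summing over the colours of each new row. The diagonal map $M \to N$ is then a map of modules, and $\fS_r$ acts on $N$ by permuting the colours.

For $I \subseteq A$ and $\gamma \colon I \to [r]$, let $p_\gamma$ be the projection onto the summands with $\pi|_I = \gamma$. Let $N_t$ be the sum of the images of $M$ under all $p_\gamma$ with $|I| \leqslant t$. These are finitely generated $\fS_r$-stable submodules, and they exhaust $N$. Inserting a row of a specified colour maps $N_t$ into $N_{t+1}$. So $\gr N$ is a module with row labels $R \oplus (R \otimes k^r)$, where the two summands act in degrees 0 and 1. It is generated by the classes of the finitely many $p_\gamma(g)$, with $g$ a generator of $M$. Therefore $\gr_{>r} N$ is finitely generated too. All these modules have rank at most $\rho$ and at most $r$ blocks.

Now fix $A$ and $m$, and localize at a point $u$ with exactly $r$ blocks. If $a$ and $b$ lie in different blocks, then $\fd_{ab}$ becomes the unit ideal. If they lie in the same block, apply Lemma \ref{lem:uniform} to $a$, $b$ and one row from each other block. This gives $\fd_{ab}^D M_u = 0$.

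Hence $N_u$ is a sum of $r!$ copies of $M_u$, indexed by the colourings whose fibres are the blocks. Such a colouring is determined by its values on $r$ representatives, so $(N_r)_u = N_u$. It also follows that $M \to N_r^{\fS_r}$ is an isomorphism at $u$. Thus $\gr_{>r} N$, and the kernel and cokernel of this map, have at most $r-1$ blocks.

By induction $\gr_{>r} N$ is tame. By Lemma \ref{lem:formal}, so are $N/N_r$, then $N_r$, and then its summand $N_r^{\fS_r}$. The cokernel of $M \to N_r^{\fS_r}$ is finitely generated, so it is tame by induction. Hence the image is tame. By Lemma \ref{lem:formal}(3) the kernel is finitely generated, so it too is tame by induction. Therefore $M$ is tame.
\end{proof}

The two theorems of the Introduction now follow.

\begin{proof}[A proof of Theorem \ref{thm:noetherian}]
Let $L$ be a submodule of a finitely generated module $M$ of finite rank. The quotient $M/L$ is tame by Proposition \ref{prop:tame}. So $L$ is finitely generated by Lemma \ref{lem:formal}(3).
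\end{proof}

\begin{proof}[A proof of Theorem \ref{thm:syzygies}]
By the axioms, every flattening of a tensor in $\cX$ has rank at most $\rho$. By Cauchy's formula, $k[\cX(V_1, \ldots, V_m)]$ therefore involves only Schur functors of $V_j^*$ with at most $\rho$ rows. The $p$-th term of its Koszul complex involves only those with at most $\rho+p$ rows. It thus suffices to bound the degrees for $\cX(W^*, V^*, \ldots, V^*)$, where $\dim V = \rho+p$, the space $W$ is arbitrary, and the copies of $V^*$ are indexed by a finite set $B$.

The coordinate ring of this variety is a polynomial functor of $W$. Let $M(A,B)$ be its multilinear part for $W = k^A$, which is a quotient of $V^{\otimes (A \times B)}$. These quotients form a module with $R = k$. Row insertion is multiplication by a linear form. Column insertion comes from the inclusion
\[
\cX(W^*, V^*, V^*, \ldots) \subseteq \cX(W^* \otimes V^*, V^*, \ldots)
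\]
followed by a linear map $W^* \otimes V^* \to W^*$. The module $M$ is cyclic. It has rank at most $\rho$, because $\fr_I$ is spanned by $(\rho+1)$-minors of flattenings when $|I| = \rho+1$.

The multilinear part of the Koszul complex computing $\Tor$ has terms
\[
Z_p(A,B) = \bigoplus_{I \subseteq A, \ |I| = p} (V^{\otimes B})^{\otimes I} \otimes \det(k^I) \otimes M(A \setminus I, B).
\]
This is a complex of finitely generated modules. The module $Z_p$ has rank at most $\rho+p$, since any $\rho+p+1$ rows include $\rho+1$ outside $I$. By Theorem \ref{thm:noetherian}, the $p$-th homology is finitely generated.

Row insertion acts on this homology as zero. So it vanishes whenever $|A|$ exceeds some $N$ independent of $B$. By Schur--Weyl duality, $\Tor_p$ vanishes in degrees greater than $N$ for all $W$ and $B$. The last assertion of the theorem is the case $p = 1$ and $\cX = \sigma_r$.
\end{proof}

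\end{document}
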